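\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}

\title{Quantile-Fair Allocations in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A bundle of indivisible items is \emph{$q$-fair} towards an agent if, with probability at least $q$, she weakly prefers it to her bundle in a random allocation. Babichenko, Feldman, Holzman and Narayan introduced this notion. They derived its feasibility for constant $q$ from the rainbow Erd\H{o}s Matching Conjecture, and asked whether $q$-fair allocations can be computed efficiently for general monotone valuations.

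We answer this question with an optimal guarantee, assuming no conjecture. For every fixed $\epsilon>0$, whenever the $q$-quantile share is feasible for $n$ agents with monotone valuations, a $(q-\epsilon)$-fair allocation can be found in randomized polynomial time using only comparisons between bundles. Without the loss of $\epsilon$, exponentially many queries are needed.

Our methods apply well beyond the original model. For arbitrary entitlements, a $\frac1{100}$-fair allocation always exists and can be found in polynomial time. When all entitlements are small the guarantee improves to $\frac1e-\epsilon$, and $\frac1e$ is best possible. Finally, for arbitrary non-monotone valuations, including bads, a constant quantile can be guaranteed by leaving at most $n-1$ items unallocated.
\end{abstract}

\section{Introduction}

Most guarantees for the fair division of indivisible items need structured preferences, such as additive or submodular ones. Once items may complement each other, no positive fraction of the proportional share or of the maximin share can be promised. Babichenko, Feldman, Holzman and Narayan \cite{BFHN} proposed to measure fairness in a different unit: the rank of an agent's bundle among the outcomes of a lottery. An agent can estimate this rank by sampling, however complicated her preferences are. We study whether an allocation in which all ranks are high is also easy to find.

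\paragraph{The model.}
There are $n\geq2$ agents and a set $[m]$ of items. Agent $i$ has a valuation $v_i:2^{[m]}\to\bR$ and an entitlement $p_i>0$, where $\sum_ip_i=1$. The valuation is \emph{monotone} if adding items never decreases it; in that case we call the items goods. An \emph{allocation} is a partition $(S_1,\dots,S_n)$ of $[m]$.

Our algorithms use \emph{comparison queries}, which ask whether $v_i(S)\geq v_i(T)$. We call an algorithm \emph{efficient} if it is randomized, runs in time polynomial in $n$ and $m$, and succeeds with probability at least $0.9$. Queries and arithmetic operations on reals, including powers, have unit cost.

\paragraph{Quantile shares.}
Let $X_p$ be the random bundle that contains each item independently with probability $p$.

\begin{definition}[$q$-fair]
A bundle $S$ is \emph{$q$-fair} towards agent $i$ if $\bP[v_i(X_{p_i})\leq v_i(S)]\geq q$. An allocation is $q$-fair if every agent's bundle is $q$-fair towards her.
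\end{definition}

For equal entitlements this is the definition of \cite{BFHN}, and the least value of a $q$-fair bundle is the \emph{$q$-quantile share}.

\begin{definition}[Feasibility threshold]
Let $q_n^*$ be the supremum of all $q$ such that every instance with $n$ equally entitled agents and monotone valuations has a $q$-fair allocation.
\end{definition}

It is shown in \cite{BFHN} that $\frac1n\leq q_n^*\leq(1-\frac1n)^{n-1}$, and that the rainbow Erd\H{o}s Matching Conjecture implies $q_n^*\geq\frac1{2e}$. Jain, Mizgerd and Ravichandran \cite{JMR} improved the conditional bound to $\frac1e$. Neither argument gives an algorithm, even if the conjecture is granted. This leads to the following question, raised in \cite[Section 5.3]{BFHN}:
\begin{center}
\emph{Can quantile-fair allocations be computed efficiently for general monotone valuations?}
\end{center}

\subsection{Our Results}

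Our main result is that efficient algorithms reach the feasibility threshold, for every number of agents.

\medskip
\noindent{\bf Theorem:} (see Theorem~\ref{thm:opt}) For every $\epsilon>0$ there is an efficient algorithm that, given $n$ equally entitled agents with monotone valuations and any $q\leq q_n^*-\epsilon$, finds a $q$-fair allocation.
\medskip

Here and below, $\epsilon$ affects the running time only through a constant factor. The loss of $\epsilon$ is unavoidable, already for two agents (see Proposition~\ref{pro:hard}). Next, we obtain explicit and unconditional guarantees, which allow the entitlements to differ arbitrarily.

\medskip
\noindent{\bf Theorem:} (see Theorems~\ref{thm:all} and~\ref{thm:small}) For all monotone valuations and all entitlements, a $\frac1{100}$-fair allocation exists and can be found efficiently. For every $\epsilon>0$ there is $\delta>0$ such that $\frac1{100}$ can be replaced by $\frac1e-\epsilon$ whenever no entitlement exceeds $\delta$.
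\medskip

The constant $\frac1e$ is optimal by the upper bound on $q_n^*$. For equal entitlements the theorem gives $q_n^*\geq\frac1{100}$ and $q_n^*\to\frac1e$. We do not determine $q_n^*$ for any particular $n\geq3$.

Finally, we drop monotonicity. A single bad rules out every quantile above $\frac1n$ \cite[Section 5.4]{BFHN}. We show that this obstacle can always be removed by setting aside a few items.

\medskip
\noindent{\bf Theorem:} (see Theorem~\ref{thm:bads}) There is an absolute constant $q>0$ such that, for arbitrary valuations and entitlements, one can efficiently find disjoint $q$-fair bundles that cover all but at most $n-1$ items.
\medskip

Giving the remaining items to distinct agents yields an allocation that is $q$-fair up to the removal of one item from each bundle.

\subsection{Steering a Random Allocation}

All our algorithms start from the lottery that defines the share. In that lottery each agent is unhappy with a small constant probability, so the expected number of unhappy agents is of order $n$. In Section~\ref{sec:tree} we replace this expectation by a potential that is computed along a binary tree of coalitions. The potential starts below $1$, it is at least $1$ whenever some agent ends up unhappy, and every item can be allocated without increasing it.

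To reach the optimal constant, we show in Section~\ref{sec:opt} that fair allocations are abundant. For a fixed number of agents, a constant fraction of all allocations are $(q_n^*-\epsilon)$-fair. Similarly, a large group of agents can almost always split its joint random bundle in a $(\frac1e-\epsilon)$-fair way by trying constantly many random splits. Such a group behaves like one agent who is rarely unhappy, and the potential then satisfies all groups at once.

\subsection{Additional Related Literature}

The closest works are \cite{BFHN} and \cite{JMR}. The former has efficient algorithms for additive, unit-demand and matroid-rank valuations. The latter proves unconditional feasibility for a weaker benchmark, in which $X_{1/n}$ is replaced by $X_{c/n}$ for a small constant $c$. For two agents, quantile guarantees arise in the bidding games of Meir, Kalai and Tennenholtz \cite{MKT}.

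Among other notions for general monotone valuations, envy-freeness up to one good can be achieved in polynomial time \cite{LMMS}. The residual maximin share is always feasible, but is NP-hard to compute \cite{RMMS}. Shares for unequal entitlements have been studied mainly for additive valuations; see \cite{BEF,BF}, and \cite{EG} for the case of small entitlements.

Several of our tools come from elsewhere. Allocating items according to a potential is the method of pessimistic estimators \cite{Rag}, and our tree is Huffman's \cite{Huf}. Lemma~\ref{lem:two} is a two-point analogue of the restricted hypercontractivity of Nourdin, Peccati and Yang \cite{NPY}. Shifting is standard for rainbow matchings \cite{HLS}. The use of duality to connect fractional matchings with small-deviation inequalities is due to Alon et al.\ \cite{AFHRRS}, and we rely on the recent proof of Feige's conjecture \cite{Fu,NW}. The potential in Appendix~\ref{ap:tail} is inspired by Borell's proof of the Ehrhard inequality \cite{Bor} and by van Handel's game version of it \cite{vH}.

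\section{Preliminary Observations}

We describe what agent $i$ accepts by a family $\cF_i\subseteq2^{[m]}$. Its \emph{failure probability} is $\bP[X_{p_i}\notin\cF_i]$. An allocation is \emph{successful} if $S_i\in\cF_i$ for all $i$. A family is \emph{increasing} if it is closed under taking supersets. Applying the definition of $q_n^*$ to indicator valuations shows that, for equal entitlements, any $n$ increasing families with failure probabilities below $q_n^*$ admit a successful allocation.

\begin{lemma}\label{lem:red}
Fix $\epsilon>0$ and let $0<q<1-\epsilon$. In polynomial time one can find bundles $T_1,\dots,T_n$ such that, with probability at least $0.99$, every family $\cF_i=\{S:v_i(S)\geq v_i(T_i)\}$ consists of $q$-fair bundles and has failure probability at most $q+\epsilon$.
\end{lemma}

\begin{proof}
Draw $M=O(\epsilon^{-2}\log n)$ copies of $X_{p_i}$, sort them by increasing value, and let $T_i$ be the one in position $\lceil(q+\epsilon/2)M\rceil$. By the Dvoretzky--Kiefer--Wolfowitz inequality, with probability at least $0.99$ all $n$ empirical distribution functions are uniformly within $\epsilon/2$ of the true ones. Both claims follow.
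\end{proof}

Membership in $\cF_i$ costs one query, and $\cF_i$ is increasing if $v_i$ is monotone. The next observation shows that no algorithm can avoid some loss in the quantile.

\begin{proposition}\label{pro:hard}
For two equally entitled agents with monotone valuations, finding a $q_2^*$-fair allocation requires $2^{\Omega(m)}$ value or comparison queries.
\end{proposition}

\begin{proof}
We have $q_2^*=\frac12$. Let $m$ be even, and let $H$ be a uniformly random set of size $m/2$ that avoids good $1$. Both agents value $S$ at $1$ if $|S|>m/2$, or if $|S|=m/2$ and $1\in S$, or if $S=H$. All other bundles have value $0$. The value $0$ has probability less than $\frac12$, so the only $\frac12$-fair partition is $\{H,[m]\setminus H\}$. Queries that do not involve $H$ have answers that do not depend on $H$. The task is therefore an unstructured search among $\binom{m-1}{m/2}$ candidates.
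\end{proof}

\section{Constant Quantiles via a Tree of Coalitions}\label{sec:tree}

\subsection{Merging Two Coalitions}

Let $0<\theta<1$ and $R\geq1$. We call an exponent $\alpha\in[\frac12,1)$ \emph{$(\theta,R)$-admissible} if $t=1/(1-\alpha)$ satisfies
\begin{equation}\label{eq:adm}
\theta(t-1)R^{t-2}\leq1.
\end{equation}

\begin{lemma}\label{lem:two}
Let $B'\leq B$ be Bernoulli variables with means $\theta p$ and $p$. Let $W=W(B)\geq0$ satisfy $W(1)\leq RW(0)$. If $t\geq2$ satisfies \eqref{eq:adm}, then $\|\bE[W\mid B']\|_t\leq\|W\|_2$.
\end{lemma}

\begin{proof}
We may assume that $0<p<1$ and $\bE W=1$. Write $W(1)=1+w$. Then $0\leq1+w\leq R$ and $\Var W=pw^2+p^2w^2/(1-p)$. The variable $U=\bE[W\mid B']$ equals $1+w$ with probability $\theta p$. Otherwise it equals $1-\theta pw/(1-\theta p)$, which is at most $1/(1-\theta p)$. Taylor's theorem gives $(1+x)^t\leq1+tx+\binom t2\max\{1,1+x\}^{t-2}x^2$ for $x\geq-1$. Hence
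\[
\bE U^t\leq1+\frac t2\left[\theta(t-1)R^{t-2}\,pw^2+\theta^2(t-1)\frac{p^2w^2}{(1-\theta p)^{t-1}}\right].
\]
By \eqref{eq:adm} we have $t-1\leq1/\theta$, so $(1-\theta p)^{t-1}\geq(1-\theta p)^{1/\theta}\geq1-p$. The bracket is thus at most $\Var W$, and $\bE U^t\leq(1+\Var W)^{t/2}=\|W\|_2^t$.
\end{proof}

\begin{lemma}\label{lem:merge}
Let $B_1,B_2$ be the indicators of disjoint events of probabilities $\theta_1p$ and $\theta_2p$, where $\theta_1+\theta_2=1$. Let $Y_k=Y_k(B_k)$ and $Y=Y(B_1+B_2)$ be nonnegative, with $Y(1)\leq R^2Y(0)$. Let $\sigma\geq0$, and let $\alpha_k$ be $(\theta_k,R)$-admissible. If $\sqrt Y\leq\sigma+Y_1^{\alpha_1}+Y_2^{\alpha_2}$ always holds, then
\[
\sqrt{\bE Y}\leq\sigma+(\bE Y_1)^{\alpha_1}+(\bE Y_2)^{\alpha_2}.
\]
\end{lemma}

\begin{proof}
Put $W=\sqrt Y$. H\"older's inequality and Lemma~\ref{lem:two} give
\[
\|W\|_2^2\leq\sigma\,\bE W+\sum_k\bE\big[Y_k^{\alpha_k}\,\bE[W\mid B_k]\big]\leq\|W\|_2\Big(\sigma+\sum_k(\bE Y_k)^{\alpha_k}\Big).\qedhere
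\]
\end{proof}

\subsection{Monotone Valuations}

Consider leaves with positive weights $p_i$ whose sum is at most $1$. Build a binary tree by repeatedly joining the two lightest parentless nodes under a new node, whose weight is the sum of theirs. An internal node $u$ has weight $p_u$ and children $u_1,u_2$ of relative weights $\theta_k=p_{u_k}/p_u$. We will use the following property:
\begin{equation}\label{eq:huff}
\text{a child of relative weight greater than $2/3$ is a leaf.}
\end{equation}
Indeed, when an internal node is created, every other parentless node has at least half its weight. The same is then true of its eventual sibling.

Given nonnegative numbers $x=(x_i)$ at the leaves, define $Q_i(x)=x_i$ and
\[
Q_u(x)=\Big(Q_{u_1}(x)^{1/(1+\theta_1)}+Q_{u_2}(x)^{1/(1+\theta_2)}\Big)^2.
\]

\begin{lemma}\label{lem:pot}
Every node $u$ has the following properties.
\begin{enumerate}
\item[(i)] If $x_i\leq\frac1{96}$ for all $i$, then $Q_u(x)\leq\frac1{75}$.
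\item[(ii)] If $Q_u(x)<1$, then $x_i<1$ for every leaf $i$ below $u$.
\item[(iii)] Let $x_i=(1-p_i)x_i^0+p_ix_i^1$ with $0\leq x_i^1\leq x_i^0$. Let $x^{(i)}$ be the vector $x^0$ with $x_i^0$ replaced by $x_i^1$. Then
\[
(1-p_u)\,Q_u(x^0)+p_u\min_{i\text{ below }u}Q_u(x^{(i)})\leq Q_u(x).
\]
\item[(iv)] If every $x_i$ changes by a factor within $e^{\pm\zeta p_i}$, then $Q_u$ changes by a factor within $e^{\pm\zeta p_u}$.
\end{enumerate}
\end{lemma}

\begin{proof}
All four statements are clear for leaves, and we proceed by induction.

(i) Put $a=\frac1{75}$. For $0<y\leq e^{-4}$ the function $\theta\mapsto y^{1/(1+\theta)}$ is convex on $[0,1]$. So if $\theta_1\in[\frac13,\frac23]$, then
\[
\sqrt{Q_u}\leq a^{3/5}+a^{3/4}\leq(0.65+0.34)\sqrt a.
\]
Otherwise say $\theta_1>\frac23$. By \eqref{eq:huff}, $\sqrt{Q_u}\leq96^{-1/(1+\theta_1)}+a^{1/(2-\theta_1)}$. This bound is convex in $\theta_1$, and it is at most $\sqrt a$ at $\theta_1=\frac23$. At $\theta_1=1$ it equals $96^{-1/2}+a<0.1154<\sqrt a$.

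(ii) If a child has value at least $1$, so does its parent.

(iii) Let $Y_u(0)=Q_u(x^0)$, and let $Y_u(1)$ be the minimum in the statement. Then $Y_u(1)\leq Y_u(0)$. Restricting the minimum to the leaves below $u_1$ gives
\[
\sqrt{Y_u(1)}\leq Y_{u_1}(1)^{1/(1+\theta_1)}+Y_{u_2}(0)^{1/(1+\theta_2)},
\]
and likewise for $u_2$. The exponent $1/(1+\theta)$ has $t=1+1/\theta$, so it is $(\theta,1)$-admissible. Apply Lemma~\ref{lem:merge} with $p=p_u$, $R=1$ and $\sigma=0$, and then the induction hypothesis.

(iv) This follows from $2/(1+\theta_k)\leq1/\theta_k=p_u/p_{u_k}$.
\end{proof}

\paragraph{The steering procedure.}
Suppose that the weights sum to $1$ and that every leaf has a decreasing \emph{penalty} $g_i:2^{[m]}\to\bR_+$. We allocate the items in the order $1,\dots,m$. If leaf $i$ holds $S_i\subseteq[j]$ after $j$ steps, put
\[
x_i=\bE\,g_i\big(S_i\cup(X_{p_i}\setminus[j])\big).
\]
The \emph{potential} is the value of $Q$ at the root. Let $x_i^1$ and $x_i^0$ be the next value of $x_i$ if leaf $i$ does or does not receive item $j+1$. Then $x_i=(1-p_i)x_i^0+p_ix_i^1$. By (iii), some recipient does not increase the potential.

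To find a good recipient, estimate $x_i^0$ and $x_i^1$ within a factor $e^{\pm\zeta p_i}$, where $\zeta=\frac1{4m}$. If the estimate of $x_i^1$ exceeds that of $x_i^0$, lower it to that value; this preserves the accuracy. Choose the recipient that minimizes the estimated potential. Apply (iii) to the estimates and (iv) twice. The true potential grows by a factor of at most $e^{2\zeta}$ per step, and so by less than $2$ overall.

Suppose that $g_i(S)$ has an unbiased estimator whose values lie between two fixed positive constants. By Hoeffding's inequality, $O(m^2p_i^{-2}\log(nm))$ samples per estimate make all estimates accurate with probability at least $0.99$.

\begin{theorem}\label{thm:all}
For all monotone valuations and all entitlements, a $\frac1{100}$-fair allocation exists and can be found efficiently.
\end{theorem}

\begin{proof}
If $p_i\leq\frac1{2m}$, then $X_{p_i}$ is empty with probability at least $\frac12$. Every bundle is then $\frac12$-fair towards agent $i$. We call such an agent \emph{trivial} and set $\cF_i=2^{[m]}$, so that no sampling is needed for her. For the other agents, take $\cF_i$ from Lemma~\ref{lem:red} with $q=\frac1{100}$ and $\epsilon=10^{-4}$.

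Run the steering procedure with $g_i(S)=10^{-4}+\mathbf 1[S\notin\cF_i]$. Initially $x_i\leq\frac1{96}$, so the final potential is below $\frac2{75}$. By (ii), $g_i(S_i)<1$ for all $i$, that is, $S_i\in\cF_i$.
\end{proof}

\subsection{Arbitrary Valuations}

Monotonicity was needed to ensure that receiving an item does not increase the value of a node. Lemma~\ref{lem:merge} also tolerates an increase by a bounded factor. We enforce such a bound by letting every internal node discard one item.

\begin{theorem}\label{thm:bads}
Let $q=2^{-48}$. For arbitrary valuations and entitlements there are disjoint bundles $S_1,\dots,S_n$, covering all but at most $n-1$ items, such that $S_i$ is $q$-fair towards agent $i$. They can be found efficiently.
\end{theorem}

\begin{proof}
We use the same tree. Every internal node is either \emph{fresh} or \emph{spent}, and initially all are fresh. Put $a=2^{-45}$, $\sigma=\sqrt a/4$ and $\alpha_k=\frac12+\frac{1-\theta_k}{15}$. Redefine
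\[
Q_u=\begin{cases}\big(\sigma+Q_{u_1}^{\alpha_1}+Q_{u_2}^{\alpha_2}\big)^2&\text{if $u$ is fresh,}\\ Q_{u_1}+Q_{u_2}&\text{if $u$ is spent.}\end{cases}
\]
A \emph{move} either gives the current item to a leaf, or discards it and turns one fresh node into a spent one. Thus at most $n-1$ items are discarded. We check the analogues of the four properties in Lemma~\ref{lem:pot}. Properties (ii) and (iv) hold as before, because $2\alpha_k\leq1/\theta_k$.

For (i), suppose that all nodes are fresh and all $x_i\leq a/4$. We claim that $Q_u\leq a$. Note that $a^{\alpha_k}=\sqrt a\cdot8^{-(1-\theta_k)}$. If $\theta_1\in[\frac13,\frac23]$, convexity gives $\sqrt{Q_u/a}\leq\frac14+8^{-1/3}+8^{-2/3}=1$. If $\theta_1>\frac23$, then $u_1$ is a leaf and $\sqrt{Q_u/a}\leq\frac14+\frac12+8^{-2/3}=1$.

For (iii), we no longer assume $x_i^1\leq x_i^0$. Let $Y_u(0)=Q_u(x^0)$. Let $Y_u(1)$ be the least value of $Q_u$ after a move within the subtree of $u$, including $u$ itself. We prove by induction that
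\[
(1-p_u)Y_u(0)+p_uY_u(1)\leq Q_u(x).
\]
If $u$ is spent, then $Y_u(B_1+B_2)\leq Y_{u_1}(B_1)+Y_{u_2}(B_2)$ in the notation of Lemma~\ref{lem:merge}, and we take expectations.

Now let $u$ be fresh. We have $\sqrt y\leq8y^{\alpha_k}$ for $y\geq a$, and $\sqrt y\leq4\sigma$ for $y\leq a$. Spending $u$ is an available move, so
\[
\sqrt{Y_u(1)}\leq\sqrt{Y_{u_1}(0)}+\sqrt{Y_{u_2}(0)}\leq8\sqrt{Y_u(0)}.
\]
Moreover, $\alpha_k$ is $(\theta_k,8)$-admissible. Indeed, $t-2\leq\frac4{13}(1-\theta_k)$, and hence
\[
(t-1)8^{t-2}\leq(8e)^{t-2}\leq e^{1-\theta_k}\leq1/\theta_k.
\]
Lemma~\ref{lem:merge} with $R=8$ completes the induction.

If $p_i\leq q/m$, put $\cF_i=\{\emptyset\}$. The empty bundle is then $q$-fair, the failure probability is at most $q$, and $x_i$ can be computed without sampling. For the other agents use Lemma~\ref{lem:red} with $\epsilon=q/2$. The penalties $g_i(S)=q/2+\mathbf 1[S\notin\cF_i]$ have mean at most $2q=a/4$. Run the steering procedure, without lowering any estimate, and choose the best move at each step. The final potential is below $2a<1$, so $S_i\in\cF_i$ for all $i$.
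\end{proof}

\section{Reaching the Feasibility Threshold}\label{sec:opt}

Consider $N\geq2$ agents with increasing families $\cF_1,\dots,\cF_N$ and total entitlement $P=\sum_ip_i\leq1$. The \emph{random assignment} gives each good independently to agent $i$ with probability $p_i$, and to nobody with probability $1-P$. Let $A_1,\dots,A_N$ be the resulting bundles, and let $L$ be their union. For any set of goods $S$, let $s(S)$ be the probability that all $N$ agents are satisfied when each good of $S$ goes independently to agent $i$ with probability $p_i/P$. Thus $s$ is increasing, and $s(L)$ is the success probability given $L$.

We call the entitlements \emph{$\xi$-balanced} if $\max_ip_i\leq(1+\xi)\min_ip_i$ and $\max_ip_i\leq\frac12$. Our algorithms rest on the following two statements. Their constants do not depend on $m$.

\begin{proposition}\label{pro:few}
For every $n\geq2$ and $\epsilon>0$ there is $c>0$ with the following property. If $n$ equally entitled agents have increasing families with failure probabilities at most $q_n^*-\epsilon$, then a uniformly random allocation is successful with probability at least $c$.
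\end{proposition}

\begin{proposition}\label{pro:group}
For every $\epsilon>0$ there are $N$ and $\xi,c>0$ with the following property. If $N$ agents with $\xi$-balanced entitlements have increasing families with failure probabilities at most $\frac1e-\epsilon$, then $\bP[s(L)<c]\leq10^{-3}$.
\end{proposition}

\subsection{Shifted Families}

A family is \emph{shifted} if it is closed under replacing a good in a bundle by a good of smaller index outside that bundle. Shifting is used only in the analysis.

\begin{lemma}\label{lem:shift}
Any increasing families can be replaced by shifted increasing families with the same failure probabilities, without increasing the probability that the random assignment satisfies all agents.
\end{lemma}

\begin{proof}
Fix $j<j'$. In every family, and for every $A$ avoiding $j$ and $j'$, replace the member $A\cup\{j'\}$ by $A\cup\{j\}$ if the latter is not a member. This replaces two sections of the family by their union and their intersection. So the family stays increasing and keeps its failure probability.

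Condition on the assignment of all other goods. Each agent is now satisfied, or cannot be satisfied, or needs one of the following: either of $j,j'$; both; specifically $j$; specifically $j'$. The operation turns the last need into a need for $j$, and changes nothing else. If both specific needs occurred, the new success probability is $0$. Otherwise the new list of needs is the old one, possibly with $j$ and $j'$ exchanged, and the success probability is unchanged.

Each nontrivial operation decreases the sum of all indices in all members. Repeating it therefore ends with shifted families.
\end{proof}

\begin{lemma}\label{lem:ignore}
Let $\cF$ be shifted and increasing, let $p\leq\frac12$, and let $J\subseteq[m]\setminus[T]$. Then
\[
\bP[X_p\setminus J\notin\cF]\leq\bP[X_p\notin\cF]+|J|\sqrt{p/T}.
\]
\end{lemma}

\begin{proof}
Remove the goods of $J$ one at a time. Suppose that $J'$ has been removed, and let $f(A)=\mathbf 1[A\setminus J'\in\cF]$. Write $\mathrm{Inf}_j=\bE[f(X_p\cup\{j\})-f(X_p\setminus\{j\})]$. Bessel's inequality gives $p(1-p)\sum_l\mathrm{Inf}_l^2\leq\Var f\leq\frac14$. For $j\in J\setminus J'$ and $l\leq T$, shiftedness gives $\mathrm{Inf}_j\leq\mathrm{Inf}_l$. So removing $j$ raises the failure probability by $p\,\mathrm{Inf}_j\leq\sqrt{p/T}$.
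\end{proof}

\subsection{Goods of Small Importance}

The next lemma says that if a few goods may be handed out for free, then feasibility is governed by the sum of the agents' Gaussian scores. We write $\Phi$ for the standard normal distribution function. Given families $\cH_1,\dots,\cH_N$, call $(A_1,\dots,A_N)$ \emph{$K$-repairable} if there are sets $D_i$, not necessarily disjoint, with $A_i\cup D_i\in\cH_i$ for all $i$ and $\sum_i|D_i|\leq KN$.

\begin{lemma}\label{lem:tail}
For every $\epsilon>0$ there are $\gamma,\xi,a\in(0,1)$, $K>0$, and an increasing function $\psi:[0,1]\to\bR\cup\{\infty\}$ with
\begin{equation}\label{eq:psi}
\Phi(\psi(x)+5\gamma)\leq x+\epsilon\qquad\text{for all }x,
\end{equation}
such that for every $N\geq2$ there is $c_N>0$ with the following property. Suppose that $N$ agents with $\xi$-balanced entitlements have increasing families $\cH_i$ whose failure probabilities $x_i$ satisfy $\sum_i\psi(x_i)\leq-4\gamma N$. Then, with probability at least $1-e^{-aN}$ over $L$,
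\[
\bP[\text{the random assignment is $K$-repairable}\mid L]\geq c_N.
\]
\end{lemma}

The proof is in Appendix~\ref{ap:tail}. To apply the lemma to shifted increasing families $\cF_i$, we split the goods into three consecutive intervals: the \emph{head} $[T]$, the \emph{reserve} $J$, and the \emph{tail}. We may assume that $m\geq T+|J|$, by adding worthless goods before shifting. For $S\subseteq[T]$ put
\[
f_i(S)=\bP\big[S\cup(X_{p_i}\cap\text{tail})\notin\cF_i\big].
\]
This quantity does not increase when goods are added to $S$ or are replaced by earlier goods. Call $L_0\subseteq[T]\cup J$ \emph{rich} if $|L_0\cap J|\geq KN$ and there are disjoint $S_1,\dots,S_N\subseteq L_0\cap[T]$ with
\begin{equation}\label{eq:rich}
\sum_i\psi(f_i(S_i))\leq-4\gamma N.
\end{equation}

\begin{lemma}\label{lem:rich}
Suppose that the entitlements are $\xi$-balanced and that $L_0$ is rich. Conditional on $L\cap([T]\cup J)=L_0$, with probability at least $1-e^{-aN}$ we have $s(L)\geq c_N(2N)^{-|L_0|}$.
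\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:tail} to the tail, with $\cH_i=\{A:S_i\cup A\in\cF_i\}$. Consider a $K$-repairable assignment $(A_i)$ of the tail. Give agent $i$ the sets $S_i$ and $A_i$, together with $|D_i|$ goods of $L_0\cap J$. These goods precede those of $D_i$, so her bundle belongs to $\cF_i$. Thus every $K$-repairable assignment of the tail is completed to a success by at least one assignment of $L_0$. Given $L$, that assignment has probability at least $(2N)^{-|L_0|}$, because $p_i/P\geq\frac1{2N}$.
\end{proof}

\subsection{A Fixed Number of Agents}

\begin{proof}[Proof of Proposition~\ref{pro:few}]
Rescale $\epsilon$ so that the failure probabilities are at most $q_n^*-3\epsilon$. By Lemma~\ref{lem:shift} we may assume that the families are shifted. Take $N=n$ and $|J|=\lceil Kn\rceil$. By Lemma~\ref{lem:ignore} we can choose $T=T(n,\epsilon)$ so that $\bE f_i(X)\leq q_n^*-2\epsilon$, where $X=X_{1/n}\cap[T]$.

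We apply the definition of $q_n^*$ to an auxiliary instance. Its goods are $[T]$ and $M$ new goods. Agent $i$ accepts a bundle that consists of $S\subseteq[T]$ and $y$ new goods if
\[
\frac{y-M/n}{\sqrt{M(n-1)}/n}>\psi(f_i(S))+4\gamma.
\]
This family is increasing. By the Central Limit Theorem, as $M\to\infty$ its failure probability tends to $\bE\,\Phi(\psi(f_i(X))+4\gamma)$. By \eqref{eq:psi} this limit is at most $q_n^*-\epsilon$. Hence for large $M$ the auxiliary instance has a successful allocation. In that allocation the left-hand sides sum to $0$, which gives \eqref{eq:rich}.

So $[T]\cup J$ is rich. Here $L=[m]$ with certainty, and Lemma~\ref{lem:rich} gives $s([m])\geq c_n(2n)^{-T-|J|}$.
\end{proof}

\subsection{Large Groups of Agents}

The constant $\frac1e$ enters through the following inequality. It was conjectured by Feige \cite{Fei} and proved in \cite{Fu,NW}, building on \cite{VT}.

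\begin{theorem*}[Feige's inequality {\cite[Corollary 1.2]{Fu}}]
If $Y$ is a finite sum of independent nonnegative random variables, each of mean at most $1$, then $\bP[Y<\bE Y+1]\geq\frac1e$.
\end{theorem*}

\begin{proof}[Proof of Proposition~\ref{pro:group}]
Rescale $\epsilon$ so that the failure probabilities are at most $\frac1e-5\epsilon$, and take the constants of Lemma~\ref{lem:tail}. Asymptotic notation refers to $N\to\infty$, with constants that depend only on $\epsilon$. Until the last step we assume that the families are shifted.

Let $p=\max_ip_i\leq2/N$ and $\ell=\lfloor\epsilon/(2p)\rfloor$. For large $N$ we have $\epsilon N/8\leq P\ell\leq\epsilon N/2$. Put $d=\lceil16K/\epsilon\rceil$ and $k=\lceil d^2/\epsilon^2\rceil$. The head consists of $k$ consecutive blocks $I_1,\dots,I_k$ of $\ell$ goods each, and the reserve has $d\ell$ goods.

\emph{Step 1: a fractional allocation of the head.} Fix an agent $i$. Let $X=X_{p_i}\cap(I_3\cup\dots\cup I_k)$, and let $G$ be an independent standard normal variable. By Lemma~\ref{lem:ignore}, ignoring the reserve raises the failure probability by at most $d\sqrt{p\ell/k}\leq\epsilon$. Ignoring $I_1\cup I_2$ raises it by at most $2p\ell\leq\epsilon$. So $\bE f_i(X)\leq\frac1e-3\epsilon$. By \eqref{eq:psi}, for a large enough $C=C(\epsilon)$ the event
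\begin{equation}\label{eq:event}
G\geq\psi(f_i(X))+5\gamma,\qquad|X|\leq C,\qquad|G|\leq C
\end{equation}
has probability greater than $1-\frac1e$. Consider the vector
\[
U=\big(|X\cap I_3|-p_i\ell,\ \dots,\ |X\cap I_k|-p_i\ell,\ G\big).
\]
Every nonnegative vector $w$ whose entries sum to $1$ satisfies $\bP[\langle w,U\rangle\leq p]\geq\frac1e$. To see this, replace $G$ by a normalized sum of $M$ random signs. For large $M$, the variable $\langle w,U\rangle/p$ then has the form $Y-\bE Y$ of Feige's inequality. The bound passes to the limit $M\to\infty$ because the half-line is closed.

It follows that the convex hull of the values of $U$ on the event \eqref{eq:event} contains a vector whose entries are all at most $2p$. Otherwise a separating hyperplane would give such a $w$ with $\langle w,U\rangle\geq2p$ throughout that event. In other words, there is a distribution over pairs $(X,G)$ satisfying \eqref{eq:event} under which every entry of $U$ has mean at most $2p$.

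\emph{Step 2: rounding.} Draw such a pair $(X^i,G^i)$ independently for every agent. The vectors are bounded and $2pN\leq4$. By Chebyshev's inequality, some outcome satisfies
\[
\sum_i|X^i\cap I_r|\leq P\ell+o(N)\quad(3\leq r\leq k),\qquad\sum_iG^i\leq o(N).
\]
Fix this outcome. For large $N$, \eqref{eq:event} gives $\sum_i\psi(f_i(X^i))\leq-4\gamma N$.

With probability $1-o(1)$, the set $L_0=L\cap([T]\cup J)$ has at least $P\ell-o(N)$ goods in every block, at least $KN$ goods in $J$, and at most $(k+d)N$ goods in total. Then for every $r\geq3$, the sets $X^i$ together demand at most $(r-2)P\ell+o(N)$ goods from blocks up to $I_r$. The supply of $L_0$ in blocks up to $I_{r-1}$ is at least $(r-1)P\ell-o(N)$, which is larger. Going through the blocks in order, we can therefore replace every good of every $X^i$ by an unused good of $L_0$ from an earlier block. This gives disjoint sets $S_i$ with $f_i(S_i)\leq f_i(X^i)$, so $L_0$ is rich.

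By Lemma~\ref{lem:rich} we can now fix $N$ and $c'>0$ such that $\bP[s(L)<c']\leq\frac1{2000}$ for all shifted families.

\emph{Step 3: general families.} Put $c=c'/2000$ and $\beta=\bP[s(L)<c]$. Add an agent $0$ with entitlement $1-P$, who receives $[m]\setminus L$ and has the increasing family $\{A:s([m]\setminus A)<c\}$. She is satisfied with probability $\beta$, and all $N+1$ agents are satisfied with probability at most $c$. Both statements remain true after we apply Lemma~\ref{lem:shift} to these $N+1$ families. Whether agent $0$ is satisfied depends only on $L$. So by Step 2, in the shifted instance all agents are satisfied with probability at least $c'(\beta-\frac1{2000})$. Hence $\beta\leq10^{-3}$.
\end{proof}

\subsection{The Algorithms}

\begin{theorem}\label{thm:small}
For every $\epsilon>0$ there is $\delta>0$ with the following property. For all monotone valuations and all entitlements with $\max_ip_i\leq\delta$, a $(\frac1e-\epsilon)$-fair allocation exists and can be found efficiently.
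\end{theorem}

\begin{proof}
As in Theorem~\ref{thm:all}, agents with $p_i\leq\frac1{2m}$ are trivial. For the other agents, Lemma~\ref{lem:red} gives increasing families of $(\frac1e-\epsilon)$-fair bundles with failure probabilities at most $\frac1e-\frac\epsilon2$. Take $N,\xi,c$ from Proposition~\ref{pro:group}, applied with $\epsilon/2$.

Sort the nontrivial agents into the classes $\delta(1+\xi)^{-l-1}<p_i\leq\delta(1+\xi)^{-l}$, for $l\geq0$. Split every class into groups of $N$ agents and fewer than $N$ leftover agents. Let $Z$ be the set of all leftover agents. We choose $\delta$ so small that
\begin{equation}\label{eq:left}
\sum_{i\in Z}\sqrt{p_i}\leq N\sqrt\delta\sum_{l\geq0}(1+\xi)^{-l/2}\leq\frac1{100}.
\end{equation}

\emph{The potential.} Choose a constant $r$ with $(1-c)^r\leq10^{-3}$. Every group becomes a leaf. Its weight is its total entitlement, and its penalty is
\[
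g(S)=10^{-3}+2(1-s(S))^r.
\]
This penalty is decreasing, and by Proposition~\ref{pro:group} its mean is at most $0.005$. Trying $r$ random splits of $S$ gives an unbiased estimator with values in $[10^{-3},3]$. Every trivial agent becomes a leaf with the constant penalty $10^{-3}$.

Each leaf has weight at most $\frac1{100}$, and their total weight is at least $\frac{99}{100}$. So we can divide the leaves into two sets, each of weight in $[\frac13,\frac23]$. Build a tree on each set, and call the roots $u$ and $u'$. For $i\in Z$, let $y_i$ be the probability that agent $i$ is satisfied by her current bundle together with a $p_i$-random subset of the unallocated goods. We steer according to
\[
\Psi=\sqrt{Q_u}+\sqrt{Q_{u'}}+\sum_{i\in Z}\frac{\sqrt{p_i}}{y_i}.
\]
Initially $\Psi\leq2/\sqrt{75}+\frac2{100}<0.26$.

\emph{One step.} We claim that if $\Psi\leq1$, then some recipient of the next good does not increase $\Psi$. Index the terms of $\Psi$ by $k\in\{u,u'\}\cup Z$. Let $t_k\leq1$ be the current value of term $k$. Let $z_k$ be its next value if the good goes elsewhere, and let $z_k-h_k$ be its next value if the good goes to the best recipient within $k$. Then $0\leq h_k\leq z_k$. Put $h=\max_kh_k$. The best choice leads to the value $\sum_kz_k-h$.

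For $k\in Z$, write $y_k=(1-p_k)y^0+p_ky^1$, where $y^0\leq y^1\leq1$ are the two possible next values. Since $y_k\geq\sqrt{p_k}$, we have $y^0\geq y_k-p_k\geq\sqrt{p_k}/2$, and so $z_k\leq2$. Also $h_k=\sqrt{p_k}\,(1/y^0-1/y^1)$, which implies $y^1/y^0\leq1+h_k/\sqrt{p_k}$. Therefore
\begin{equation}\label{eq:z1}
t_k=z_k-p_kh_k\,\frac{y^1}{y_k}\geq z_k-p_kh-\sqrt{p_k}\,h^2.
\end{equation}
For $k\in\{u,u'\}$, Lemma~\ref{lem:pot}(iii) gives
\[
t_k^2\geq(1-p_k)z_k^2+p_k(z_k-h_k)^2=(z_k-p_kh_k)^2+p_k(1-p_k)h_k^2.
\]
In particular $z_k\leq\sqrt3$, and so $h\leq2$. Since $t_k\leq1$ and $p_k(1-p_k)\geq\frac29$, we get $t_k\geq z_k-p_kh_k+h_k^2/9$. The function $x\mapsto-p_kx+x^2/12$ decreases on $[0,2]$. Hence
\begin{equation}\label{eq:z2}
t_k\geq z_k-p_kh+h^2/12.
\end{equation}
Summing \eqref{eq:z1} and \eqref{eq:z2} and using \eqref{eq:left} gives $\Psi\geq\sum_kz_k-h$. This proves the claim.

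\emph{Conclusion.} As in the steering procedure, we apply the claim to estimates. For $i\in Z$, the numbers $y^0,y^1$ are at least $\sqrt{p_i}/2\geq1/\sqrt{8m}$. So polynomially many samples estimate them within a factor $e^{\pm\zeta}$, and we may truncate the estimates to keep $y^0\leq y^1\leq1$. By induction the true potential stays below $0.52$, and its estimate stays below $1$.

At the end, $y_i\neq0$ for every $i\in Z$, so these agents are satisfied. By Lemma~\ref{lem:pot}(ii), the bundle $S$ of every group has $g(S)<1$, and hence $(1-s(S))^r<\frac12$. Trying $O(r\log n)$ random splits in each group satisfies all groups with probability at least $0.99$.
\end{proof}

\begin{theorem}\label{thm:opt}
For every $\epsilon>0$ there is an efficient algorithm that, given $n$ equally entitled agents with monotone valuations and a number $0<q\leq q_n^*-\epsilon$, finds a $q$-fair allocation.
\end{theorem}

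\begin{proof}
Take $\delta$ from Theorem~\ref{thm:small}, applied with $\epsilon/2$. Choose $n_0\geq1/\delta$ so that $(1-\frac1n)^{n-1}\leq\frac1e+\frac\epsilon2$ for all $n\geq n_0$. If $n\geq n_0$, then $q\leq\frac1e-\frac\epsilon2$ and Theorem~\ref{thm:small} applies.

If $n<n_0$, use Lemma~\ref{lem:red} to obtain families of $q$-fair bundles with failure probabilities at most $q_n^*-\frac\epsilon2$. Then test uniformly random allocations. By Proposition~\ref{pro:few}, a number of trials that depends only on $\epsilon$ finds a successful one with probability at least $0.99$.
\end{proof}

\section{Discussion}

\subsection{The Remaining Constants}
It is conjectured in \cite{BFHN} that $q_n^*=(1-\frac1n)^{n-1}$. We leave this open. By Theorem~\ref{thm:opt}, any lower bound on $q_n^*$ yields an efficient algorithm with essentially the same guarantee, even if its proof is not constructive. For unrestricted entitlements, the best constant lies between $\frac1{100}$ and $\frac1e$.

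\subsection{Running Time}
The dependence on $\epsilon$ in Theorems~\ref{thm:small} and~\ref{thm:opt} is very poor, and we do not know whether it can be made polynomial. Theorem~\ref{thm:all} involves no such constants. Its algorithm also allocates the goods irrevocably, in any prescribed order.

\subsection{Allocation of Bads}
The constant in Theorem~\ref{thm:bads} is tiny and surely far from optimal. The number of unallocated items, however, must be linear in $n$. Suppose that there are fewer than $qn$ items, that the entitlements are equal, and that every nonempty bundle is worse than the empty one. Then only the empty bundle is $q$-fair, and no item can be allocated.

\appendix

\section{Proof of Lemma~\ref{lem:tail}}\label{ap:tail}

We tilt the random assignment so that it is usually repairable. The tilt keeps the law of $L$, and its relative entropy is bounded independently of the number of goods.

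\paragraph{The function $\psi$.}
For $b\geq1$, let $V(z)=z^2/2$ if $|z|\leq b$, and $V(z)=b|z|-b^2/2$ otherwise. Then $V'$ is $1$-Lipschitz, $|V'|\leq b$, and $V'(z)\leq z$ for $z\geq-b$. Let $F$ be the distribution function whose density is proportional to $e^{-V}$, and put
\[
\psi(x)=F^{-1}\big(F(-b)+(1-F(-b))x\big).
\]
Thus $\psi\geq-b$ and $\psi(1)=\infty$. As $b\to\infty$, $F$ tends uniformly to $\Phi$ and $F(-b)\to0$. So \eqref{eq:psi} holds for a large $b$ and a small $\gamma\in(0,1)$, which we now fix. Put $\xi=\gamma/b$ and $\kappa=4b^2/\gamma$. We will also use a sufficiently small $\eta=\eta(\epsilon)\leq1/\kappa$. Implied constants below depend only on $b$ and $\gamma$.

Define $\Gamma_z(u)=F^{-1}(F(z)+F'(z)u)-z$. Then $\Gamma_z(0)=0$, $\Gamma_z'=e^{V(z+\Gamma_z)-V(z)}$ and $\Gamma_z''=V'(z+\Gamma_z)(\Gamma_z')^2$. Hence, uniformly in $z$, for $|u|\leq\eta$ we have
\begin{equation}\label{eq:taylor}
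\tfrac12|u|\leq|\Gamma_z(u)|\leq2|u|,\qquad\Gamma_z(u)=u+\tfrac12V'(z)u^2+O(|u|^3).
\end{equation}

\paragraph{The tilted process.}
We handle the goods one at a time, starting from $A_i=D_i=\emptyset$. Let $x_i$ be the probability that $A_i\cup D_i$, together with a $p_i$-random subset of the unhandled goods, lies outside $\cH_i$. Put
\[
z_i=\psi(x_i),\qquad\Sigma=\sum_iz_i+\frac\eta4\sum_i|D_i|.
\]
Initially $\Sigma\leq-4\gamma N$, and always $\Sigma\geq-bN$. If $\Sigma>-3\gamma N$ after some step, the process \emph{stops}, and the remaining goods are assigned without a tilt.

Consider the next good before stopping. Since $\cH_i$ is increasing and $F(z_i)$ is an affine function of $x_i$, there is $h_i\geq0$ with the following property. The score $z_i$ changes by $\Gamma_{z_i}(-(1-p_i)h_i)$ if the good joins $A_i\cup D_i$, and by $\Gamma_{z_i}(p_ih_i)$ otherwise. A step has two parts.

First, for every $i$ with $h_i>\eta$, add the good to $D_i$. By \eqref{eq:taylor} this lowers $z_i$ by at least $\eta/4$, so $\Sigma$ does not increase. The recipient of the good no longer matters to this agent, and we reset $h_i=0$. Now all $h_i$ lie in $[0,\eta]$.

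Second, let $\bar h=\sum_ip_ih_i/P$. Give the good to agent $i$ with probability
\[
\pi_i=p_i\big(1+\kappa(h_i-\bar h)\big)\in[0,2p_i],
\]
and to nobody with probability $1-P$. Let $\bQ$ be the law of the resulting assignment. Since $\sum_i\pi_i=P$ at every step, $L$ has the same law under $\bQ$ as under $\bP$.

\paragraph{The drift.}
Let $B_i$ indicate that agent $i$ receives the good, and put $u_i=h_i(p_i-B_i)$. The second part of the step changes $\Sigma$ by $\Delta=\sum_i\Gamma_{z_i}(u_i)$. Write
\[
H=\sum_ip_ih_i^2,\qquad\Lambda=\sum_ip_i(h_i-\bar h)^2\leq H,\qquad\beta_i=(1-p_i)V'(z_i).
\]
Conditional on the past, $\bE\sum_iu_i=-\kappa\Lambda$ and $\bE u_i^2=p_ih_i^2(1-p_i+O(\eta))$. So \eqref{eq:taylor} gives
\[
\bE\Delta=-\kappa\Lambda+\frac12\sum_ip_i\beta_ih_i^2+O(\eta H).
\]
The numbers $p_i(1-p_i)/P$ are within a factor $1+\xi$ of each other, and their sum $\omega$ is at least $\frac12$. Also $\sum_iV'(z_i)\leq\Sigma\leq-3\gamma N$. Hence $\bar\beta=\sum_ip_i\beta_i/P$ is at most $\omega(-3\gamma+\xi b)\leq-\gamma$. By the Cauchy--Schwarz inequality,
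\[
\sum_ip_i\beta_ih_i^2=\bar\beta H+\sum_ip_i(\beta_i-\bar\beta)(h_i^2-\bar h^2)\leq-\gamma H+4b\sqrt{\Lambda H}\leq-\frac\gamma2H+2\kappa\Lambda.
\]
For small enough $\eta$ we conclude that
\begin{equation}\label{eq:drift}
\bE\Delta\leq-\gamma H/5.
\end{equation}

Next, $|\Delta|\leq2\sum_ip_ih_i+2\sum_ih_iB_i$. This gives $|\Delta|\leq4\eta$ and $\bE\Delta^2\leq24H$. With $\lambda=\gamma/120$ we obtain
\[
\bE e^{\lambda\Delta}\leq1+\lambda\bE\Delta+\lambda^2\bE\Delta^2\leq1.
\]
Thus $e^{\lambda\Sigma}$ is a supermartingale up to the stopping time, and the process stops with probability at most $e^{-\lambda\gamma N}$.

If the process does not stop, then at the end $\Sigma<0$. Every $x_i$ is then $0$ or $1$, and $\psi(1)=\infty$, so $A_i\cup D_i\in\cH_i$ for all $i$. Moreover $\sum_i|D_i|\leq4bN/\eta$. Setting $K=4b/\eta$ and $a=\lambda\gamma/2$, we have
\begin{equation}\label{eq:rep}
\bQ[\text{the assignment is $K$-repairable}]\geq1-e^{-2aN}.
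\end{equation}

\paragraph{Removing the tilt.}
The relative entropy of one tilted step is at most $\sum_i(\pi_i-p_i)^2/p_i=\kappa^2\Lambda\leq\kappa^2H$. Since $\Sigma$ starts below $0$ and never falls below $-bN$, \eqref{eq:drift} shows that the expected sum of $H$ over all tilted steps is at most $5bN/\gamma$. By the chain rule, $\mathrm{KL}(\bQ\,\|\,\bP)\leq5\kappa^2bN/\gamma$.

Let $s'(L)$ be the $\bP$-probability, given $L$, that the assignment is $K$-repairable. For $c\in(0,1)$, let $E$ be the event that the assignment is $K$-repairable and $s'(L)<c$. Then $\bP[E]\leq c$, and the data processing inequality gives
\[
\bQ[E]\leq\frac{\mathrm{KL}(\bQ\,\|\,\bP)+\ln2}{\ln(1/c)}.
\]
Choose $c=c_N$, depending only on $\epsilon$ and $N$, so that this is at most $e^{-aN}-e^{-2aN}$. Since $L$ has the same law under both measures, \eqref{eq:rep} gives
\[
\bP[s'(L)<c_N]\leq\bQ[E]+e^{-2aN}\leq e^{-aN}.
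\]
This completes the proof. \qed

\end{document}
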